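\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\cald}{\mathcal{D}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\thin}{\operatorname{thin}}
\newcommand{\vol}{\operatorname{vol}}

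\title[$L^2$-torsion and the volume under epimorphisms]
{$L^2$-torsion and the volume under epimorphisms of $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an epimorphism of knot groups increases the simplicial volume by at most a universal factor. This follows from an inequality for $L^2$-acyclic epimorphisms of $3$-manifold groups. Its leading term is optimal, and its error term is the volume covered by the short loops in the kernel. If these loops cover only a small proportion of the source and the target is hyperbolic, then the volume does not increase at all. The proof compares both volumes with the $L^2$-torsion of the covering associated to the epimorphism.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Epimorphisms of knot groups and the volume}

As in~\cite{FL}, we use the word \emph{admissible} for compact connected orientable irreducible $3$-manifolds with infinite fundamental group and empty or toroidal boundary. For such a manifold $M$ let $\vol(M)$ be the sum of the volumes of the hyperbolic pieces of its Jaco-Shalen-Johannson decomposition. Up to a fixed factor this is the simplicial volume. For a knot $K\subset S^3$ with exterior $X_K$ we put $\vol(K)=\vol(X_K)$.

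Simon's problem~\cite[Problem~1.12]{Kirby} asks in which ways an epimorphism $\pi_1(X_K)\to\pi_1(X_{K'})$ forces $K'$ to be simpler than $K$. Agol and Liu~\cite{AL} proved that for given $K$ only finitely many knot groups occur as targets. Friedl and L\"uck~\cite{FL} introduced twisted $L^2$-Euler characteristics in order to compare the genera of $K$ and $K'$, and S\'anchez-Peralta~\cite{SP} has recently proved the expected inequality. We study the companion question for the volume, which is also commonly attributed to Simon, compare~\cite{AL,SW}.

\begin{question}\label{que:volume}
Does the existence of an epimorphism $\pi_1(X_K)\to\pi_1(X_{K'})$ imply $\vol(K')\le\vol(K)$?
\end{question}

By work of Gromov and Thurston~\cite{Gromov,Thurston} the answer is positive if the epimorphism comes from a proper map of non-zero degree. Their argument says nothing about epimorphisms which kill the longitude. The best general estimate known to us is due to Agol and Liu~\cite{AL}, who extend an argument of Cooper~\cite{Cooper} to bound $\vol(K')$ linearly by the presentation length of $\pi_1(X_K)$. The presentation length is unbounded on knots of bounded volume, for instance on twist knots. Our first result is a bound in terms of the volume alone.

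\begin{theorem}[The volume is monotone up to a universal factor]\label{the:linear}
There is a constant $C$ with the following properties.
\begin{enumerate}[font=\normalfont]
\item If $K$ and $K'$ are knots and there is an epimorphism $\pi_1(X_K)\to\pi_1(X_{K'})$, then
\[
\vol(K')\,\le\, C\cdot\vol(K);
\]
\item If a map $M\to N$ of admissible $3$-manifolds is surjective on fundamental groups and bijective on rational homology, then $\vol(N)\le C\cdot\vol(M)$.
\end{enumerate}
\end{theorem}

The maps in (2) are those of~\cite[Conjecture~0.5]{FL}. Together with Lackenby's volume estimates~\cite{Lackenby}, assertion (1) shows that the twist number of hyperbolic alternating knots is also monotone under epimorphisms up to a universal factor.

\subsection{The thin volume of an epimorphism}

Theorem~\ref{the:linear} is a consequence of a finer inequality, for which we need three notions. Let $\mu\colon\pi_1(M)\to G=\pi_1(N)$ be an epimorphism, where $M$ and $N$ are admissible.

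We call $\mu$ \emph{$L^2$-acyclic} if all $L^2$-Betti numbers $b_n^{(2)}(\overline M;\caln(G))$ of the associated $G$-covering vanish. This holds for all epimorphisms of knot groups, see Lemma~\ref{lem:acyclic}. Some condition of this kind is needed, since a group with a non-abelian free quotient surjects onto all two-bridge knot groups.

\begin{definition}[Thin volume]\label{def:thin}
For $R>0$ and a hyperbolic piece $P$ of $M$, equipped with its complete metric, let $P^\mu_R\subseteq P$ be the set of points lying on a loop of length less than $R$ which is essential in $P$ and is killed by $\mu$. Put
\[
\thin_R(\mu)\,:=\,\sum_P\vol(P^\mu_R)\quad\in[0,\vol(M)].
\]
\end{definition}

Notice that short geodesics which survive under $\mu$ do not contribute.

\begin{definition}[Degenerate epimorphism]\label{def:degenerate}
We call $\mu$ \emph{degenerate} if there are a closed connected oriented $3$-manifold $W=M\cup_{\partial M}U$ and a map $f\colon W\to N$ with the following properties:
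\begin{itemize}
\item $f|_M$ induces $\mu$;
\item $U$ is a possibly empty union of Seifert manifolds along boundary tori, and $f$ kills none of their regular fibers;
\item $f_*[W]=0$ holds in $H_3(N;\IZ)$.
\end{itemize}
\end{definition}

For closed manifolds this means that the degree is zero. An epimorphism of knot groups which kills the longitude is degenerate, since we can take for $W$ the $0$-surgery.

\begin{theorem}[Inequality of the volume]\label{the:main}
For every $\varepsilon>0$ there are $R,C>0$ such that the following holds for all admissible $3$-manifolds $M$ and $N$ and all $L^2$-acyclic epimorphisms $\mu\colon\pi_1(M)\to\pi_1(N)$.
\begin{enumerate}[font=\normalfont]
\item We have
\[
\vol(N)\,\le\,(1+\varepsilon)\cdot\vol(M)+C\cdot\thin_R(\mu);
\]
\item If $\mu$ is degenerate, then
\[
2\cdot\vol(N)\,\le\,(1+\varepsilon)\cdot\vol(M)+C\cdot\thin_R(\mu).
\]
\end{enumerate}
\end{theorem}

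\begin{example}[The leading terms are optimal]
For (1) consider the identity. For (2) let $K'$ be a hyperbolic knot and let $K$ be its connected sum with its reversed mirror image. Then $X_K$ is the double of $X_{K'}$ along a meridional annulus. The folding map kills the longitude and is $\pi_1$-injective on both hyperbolic pieces. Thus we get a degenerate epimorphism with $\thin_R(\mu)=0$ for all $R$ and $2\cdot\vol(K')=\vol(K)$.
\end{example}

\subsection{Monotonicity of the volume}

The factor two in Theorem~\ref{the:main} leaves room to absorb a small error term. This gives the exact inequality asked for in Question~\ref{que:volume}.

\begin{theorem}[Monotonicity for small thin volume]\label{the:exact}
There are constants $R,\delta>0$ with the following property. Let $\mu\colon\pi_1(M)\to\pi_1(N)$ be an $L^2$-acyclic epimorphism, where $M$ and $N$ are admissible. Suppose that $N$ is hyperbolic or that $\mu$ is degenerate. If $\thin_R(\mu)\le\delta\cdot\vol(M)$, then
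\[
\vol(N)\,\le\,\vol(M).
\]
\end{theorem}

The condition on the thin volume holds for every $\mu$ if $M$ is hyperbolic and close enough to $\IH^3$ in the sense of Benjamini-Schramm~\cite{ABBGNRS}. For knots we get the following.

\begin{corollary}\label{cor:knots}
There is a constant $L$ with the following property. Let $K$ and $K'$ be hyperbolic knots such that the longitude of $K$ has length at least $L$ on the maximal cusp. If some epimorphism $\pi_1(X_K)\to\pi_1(X_{K'})$ kills no closed geodesic of length less than $L$, then $\vol(K')\le\vol(K)$.
\end{corollary}

We do not settle Question~\ref{que:volume} in full. Our constants are not explicit, and we do not know whether one can take $C=1$ in Theorem~\ref{the:linear}. Remark~\ref{rem:limit} shows where the method stops.

\subsection{Methods of proof}

Friedl and L\"uck compare the Thurston norms of $M$ and $N$ through an invariant of the $G$-covering $\overline M$. We follow this pattern, with the $L^2$-torsion in place of the twisted $L^2$-Euler characteristic.

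The lower bound for the torsion is algebraic. It is a degree zero counterpart of the splitting of a degree one map in surgery theory~\cite[Chapter~2]{Wall}. Poincar\'e duality exhibits two copies of the chain complex of $\widetilde N$, and what remains is a single matrix over $\IZ G$.

The upper bound is analytic. It uses the comparison of heat kernels familiar from the study of torsion growth~\cite{ABBGNRS,BV}. As in L\^e's theorem~\cite{Le}, we need only a one-sided estimate, so small eigenvalues on $1$-forms do no harm.

The torsion of $\overline M$ itself is not bounded in terms of $\vol(M)$, because Margulis tubes and Seifert pieces can contribute arbitrarily much. We therefore replace these parts by standard ones, in a way which preserves $L^2$-acyclicity.

\section{Brief review of the $L^2$-torsion}

From now on $N$ is an admissible $3$-manifold and $G=\pi_1(N)$. Recall that $N$ is aspherical and that $G$ is torsion-free and residually finite~\cite{AFW}.

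For a finite based free $\IZ G$-chain complex $C_*$ whose $L^2$-Betti numbers vanish we put
\[
\tau(C_*)\,:=\,\sum_n(-1)^n\cdot\ln{\det}_{\caln(G)}(c_n),
\]
where $\det_{\caln(G)}$ is the Fuglede-Kadison determinant. This is the negative of the $L^2$-torsion of~\cite{Lueck}.

Let $X$ be a finite $CW$-complex with a map to $N$, and let $\overline X\to X$ be the pullback of the universal covering. We call $X$ \emph{$L^2$-acyclic} if $C_*(\overline X)$ is, and then write $\tau(X)=\tau(C_*(\overline X))$. By the \emph{image} of a connected subspace we mean the image of its fundamental group in $G$. It is trivial or infinite.

\begin{theorem}[Basic properties]\label{the:basic}\
\begin{enumerate}[font=\normalfont]
\item\label{basic:det} Every matrix over $\IZ G$ has Fuglede-Kadison determinant at least $1$;
\item\label{basic:cone} The number $\tau(C_*)$ depends only on the $\IZ G$-chain homotopy type. It changes sign under suspension and satisfies $\tau(C^{3-*})=\tau(C_*)$. For a chain map $f_*\colon C_*\to D_*$ of $L^2$-acyclic complexes we have $\tau(\cone(f_*))=\tau(D_*)-\tau(C_*)$;
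\item\label{basic:sum} If $X=X_1\cup_{X_0}X_2$ and the $X_i$ are $L^2$-acyclic, then so is $X$, and $\tau(X)=\tau(X_1)+\tau(X_2)-\tau(X_0)$;
\item\label{basic:vol} The manifold $N$ is $L^2$-acyclic and $6\pi\cdot\tau(N)=\vol(N)$;
\item\label{basic:skew} The division closure $\cald=\cald(G)$ of $\IQ G$ in the algebra of operators affiliated to $\caln(G)$ is a skew field, and $b_n^{(2)}(\overline X;\caln(G))=\dim_\cald H_n(X;\cald)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see~\cite[Theorem~13.3]{Lueck}. In particular all our complexes are of determinant class. For (2) and (3) see~\cite[Theorems~3.35 and~3.93, Lemma~13.6]{Lueck}. Assertion (4) is due to Lott-L\"uck and L\"uck-Schick~\cite{LS}, see~\cite[Theorems~4.1 and~4.3]{Lueck}. For (5) see~\cite[Theorems~3.2 and~3.8]{FL}.
\end{proof}

\begin{lemma}\label{lem:tori}
Let $W$ be a compact connected orientable $3$-manifold with empty or toroidal boundary, together with a map to $N$.
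\begin{enumerate}[font=\normalfont]
\item If $W$ is a Seifert manifold whose regular fiber has infinite image, then $W$ is $L^2$-acyclic and $\tau(W)=0$;
\item Cut $W$ along disjoint tori with infinite image into pieces $Q_j$. Then $W$ is $L^2$-acyclic if and only if all $Q_j$ are, and in this case $\tau(W)=\sum_j\tau(Q_j)$;
\item Suppose that $W$ has infinite image. Then $W$ is $L^2$-acyclic if and only if $H_1(W;\cald)=0$. In this case every boundary torus has infinite image.
\end{enumerate}
\end{lemma}

\begin{proof}
A circle with infinite image is $L^2$-acyclic with $\tau=0$, since $g-1$ is non-zero and has determinant $1$ for $g\ne1$. By the sum formula the same holds for a torus with infinite image, which is a union of two annuli with infinite image. A Seifert manifold is assembled from fibered solid tori along fibered annuli and tori. This gives (1). Assertion (2) follows from the Mayer-Vietoris sequence and the sum formula.

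In (3) we have $H_0(W;\cald)=0$, and $H_3(W;\cald)=0$ by Poincar\'e duality. The first claim follows from $\chi(W)=0$. If $W$ is $L^2$-acyclic, duality gives $H_*(W,\partial W;\cald)=0$ and hence $H_0(\partial W;\cald)=0$.
\end{proof}

\section{Twice the volume of the target is a lower bound for the $L^2$-torsion}

\begin{definition}[Degree zero model]
A \emph{degree zero model} for $N$ is a closed connected oriented $3$-manifold $W$ with a map $f\colon W\to N$ such that $\pi_1(f)$ is surjective, $W$ is $L^2$-acyclic, and $f_*[W]=0$ holds in $H_3(N;\IZ)$.
\end{definition}

\begin{theorem}[Lower bound for the $L^2$-torsion]\label{the:lower}
Every degree zero model $W$ for $N$ satisfies
\[
6\pi\cdot\tau(W)\,\ge\,2\cdot\vol(N).
\]
\end{theorem}

In this section $H^n(E_*)$ denotes the cohomology of $\operatorname{Hom}_{\IZ G}(E_*,\IZ G)$.

\begin{lemma}\label{lem:two-term}
Let $E_*$ be an $L^2$-acyclic finite free $\IZ G$-chain complex with $H_n(E_*)=0$ for $n\le0$ and $H^n(E_*)=0$ for $n\ge3$. Then $\tau(E_*)\ge0$.
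\end{lemma}

\begin{proof}
If the lowest non-zero chain module $E_m$ has degree $m\le0$, then $e_{m+1}$ is split surjective. Up to chain homotopy equivalence we can delete $E_m$ and replace $E_{m+1}$ by the stably free module $\ker(e_{m+1})$. Dually, if the highest non-zero chain module $E_m$ has degree $m\ge3$, then $e_m$ is split injective, and we can delete $E_m$ and replace $E_{m-1}$ by the cokernel of $e_m$.

We end with a complex of stably free modules in degrees $1$ and $2$. After adding the identity of a free module it is given by a matrix $A$ over $\IZ G$. Theorem~\ref{the:basic}~\eqref{basic:det} and~\eqref{basic:cone} give $\tau(E_*)=\ln\det_{\caln(G)}(A)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:lower}]
Put $C_*=C_*(\overline W)$ and $D_*=C_*(\widetilde N)$. Both complexes are concentrated in degrees $0$ to $3$. Since $\overline W$ is connected and $\widetilde N$ is simply connected, we have
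\begin{equation}\label{eq:low}
H_0(f_*)\colon H_0(C_*)\xrightarrow{\cong}H_0(D_*)\qquad\text{and}\qquad H_1(D_*)=0.
\end{equation}
Consider the chain map
\[
g_*\colon D^{3-*}\xrightarrow{f^{3-*}}C^{3-*}\xrightarrow{-\cap[W]}C_*.
\]
By naturality of the cap product, $f_*\circ g_*$ is chain homotopic to the cap product with $f_*[W]=0$. Hence it is nullhomotopic. Let $K_*=\Sigma^{-1}\cone(f_*)$, with its canonical map $i_*\colon K_*\to C_*$. A nullhomotopy defines a chain map $h_*\colon D^{3-*}\to K_*$ with $i_*\circ h_*=g_*$. The complex $E_*=\cone(h_*)$ is $L^2$-acyclic, and
\[
\tau(E_*)=\tau(K_*)-\tau(D^{3-*})=\tau(W)-2\cdot\tau(N).
\]
By Theorem~\ref{the:basic}~\eqref{basic:vol} it remains to check the hypotheses of Lemma~\ref{lem:two-term}.

From~\eqref{eq:low} we get $H_n(K_*)=0$ for $n\le0$. Since $D^{3-*}$ vanishes in negative degrees, $H_n(E_*)=0$ follows for $n\le0$.

The long exact cohomology sequence of $K_*\to C_*\to D_*$ shows that $H^n(K_*)=0$ for $n\ge4$ and that $H^3(i_*)$ is surjective. Under Poincar\'e duality the map
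\[
H^3(g_*)=H^3(h_*)\circ H^3(i_*)\colon H^3(C_*)\to H^3(D^{3-*})=H_0(D_*)
\]
corresponds up to sign to $H_0(f_*)$, so it is bijective. Hence $H^3(h_*)$ is bijective. Moreover $H^2(D^{3-*})=H_1(D_*)=0$. The exact sequence
\[
H^2(D^{3-*})\to H^3(E_*)\to H^3(K_*)\xrightarrow{\cong}H^3(D^{3-*})\to H^4(E_*)\to0
\]
gives $H^3(E_*)=H^4(E_*)=0$. Finally $E_n=0$ holds for $n\ge5$.
\end{proof}

\section{The $L^2$-torsion of coverings with bounded geometry}

Let $b=(b_0,b_1,\ldots)$ be a sequence of positive numbers. A complete Riemannian manifold has \emph{$b$-bounded geometry} if its injectivity radius is at least $1/b_0$ and the $j$th covariant derivative of its curvature tensor has norm at most $b_j$ for all $j\ge0$.

\begin{theorem}[Upper bound for the $L^2$-torsion]\label{the:upper}
Given $b$ and $\varepsilon>0$, there are $r\ge2$ and $A>0$, independent of $N$, with the following property.

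Let $W$ be a closed connected oriented Riemannian $3$-manifold with a map to $N$. Suppose that $W$ is $L^2$-acyclic and that $\overline W$ has $b$-bounded geometry. Let $Y\subseteq W$ be a measurable set such that for every point of $\overline W$ over $Y$ the open $r$-ball around it is isometric, as a pointed space, to an $r$-ball in $\IH^3$. Then
\[
6\pi\cdot\tau(W)\,\le\,(1+\varepsilon)\cdot\vol(Y)+A\cdot\vol(W\setminus Y).
\]
\end{theorem}

Here $\vol$ is the Riemannian volume. No lower bound on the injectivity radius of $W$ itself is required. The next estimate is known, compare~\cite{CF}. We include a proof because we need the constant to be uniform.

\begin{lemma}\label{lem:heat}
There is a constant $a$, depending only on $b$, such that the heat kernel $p_t$ on functions of every connected non-compact $3$-manifold with $b$-bounded geometry satisfies $p_t(x,x)\le a\cdot t^{-1/2}$ for all $x$ and all $t\ge1$.
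\end{lemma}

\begin{proof}
We write $c$ for various constants depending only on $b$. Put $q=p_t(x,x)=\|p_{t/2}(x,-)\|_2^2$ and $u=p_{t+1}(x,-)$. The spectral theorem gives $\|u\|_2^2\le q$ and $\|\nabla u\|_2^2\le q/t$.

Choose a minimizing geodesic ray $\gamma$ starting at $x$. For $j=0,1,2,\ldots$ let $u_j$ be the mean value of $u$ on the unit ball around $\gamma(j)$. Every point lies in at most five of the balls of radius $2$ around the points $\gamma(j)$. The lower bound for the volume of unit balls and the Poincar\'e inequality on balls of radius $2$, see~\cite{Buser}, give
\[
\sum_ju_j^2\le c\cdot q\qquad\text{and}\qquad\sum_j(u_j-u_{j+1})^2\le c\cdot q/t.
\]
By the Cauchy-Schwarz inequality
\[
u_0^2=\sum_j(u_j-u_{j+1})(u_j+u_{j+1})\le c\cdot q\cdot t^{-1/2}.
\]
The Harnack inequality of Li and Yau~\cite{LY} gives $q\le c\cdot u_0$ for $t\ge1$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:upper}]
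For $x\in W$ let $k_n(t,x)$ be the pointwise trace of the heat kernel on $n$-forms of $\overline W$ at a lift of $x$. The Hodge star operator gives $k_n=k_{3-n}$, so that
\[
k\,:=\,\sum_n(-1)^n\cdot n\cdot k_n\,=\,k_1-3k_0.
\]
We use two standard consequences of bounded geometry and finite propagation speed, see~\cite{CGT} and~\cite[Section~2]{LS}. Fix $T\ge1$. There is a constant $c_T$, depending only on $b$ and $T$, such that for $0<t\le T$ we have:
\begin{enumerate}
\item[(a)] $|k(t,x)-\alpha t^{-3/2}-\beta(x)t^{-1/2}|\le c_T\cdot t^{1/2}$ for $x\in W$. Here $\alpha$ is a universal constant and $\beta$ is a universal multiple of the scalar curvature;
\item[(b)] $|k(t,x)-k^{\IH}(t)|\le c_T\cdot\exp(-r^2/(c_Tt))$ for $x\in Y$ and $r\ge2$. Here $k^{\IH}$ is the corresponding function of $\IH^3$.
\end{enumerate}
Define
\[
w_T(x)=-\frac12\int_0^T\bigl(k(t,x)-\alpha t^{-3/2}-\beta(x)t^{-1/2}\bigr)\frac{dt}{t}
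+\frac{\alpha}{3}T^{-3/2}+\beta(x)T^{-1/2},
\]
and let $w_T^{\IH}$ be the corresponding number for $\IH^3$.

Burghelea, Friedlander, Kappeler and McDonald~\cite{BFKM} proved that the analytic and the topological $L^2$-torsion of a covering of determinant class of a closed manifold agree, see also~\cite[Definition~3.128 and Theorem~3.149]{Lueck}. Since $W$ is $L^2$-acyclic, this says
\begin{equation}\label{eq:CM}
\tau(W)=\int_Ww_T(x)\,dx-\frac12\int_W\int_T^\infty k(t,x)\,\frac{dt}{t}\,dx.
\end{equation}
If we apply~\eqref{eq:CM} to the universal covering of a closed hyperbolic $3$-manifold, we get $\lim_{T\to\infty}w_T^{\IH}=1/(6\pi)$ from Theorem~\ref{the:basic}~\eqref{basic:vol}.

Since $W$ is $L^2$-acyclic, it has infinite image, and so the components of $\overline W$ are non-compact. From $k_1\ge0$ and Lemma~\ref{lem:heat} we get $-k(t,x)\le3a\cdot t^{-1/2}$ for $t\ge1$. Thus~\eqref{eq:CM} implies
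\[
\tau(W)\le\int_W\bigl(w_T(x)+3a\cdot T^{-1/2}\bigr)\,dx.
\]
Choose $T$ with $6\pi\cdot(w_T^{\IH}+3aT^{-1/2})\le1+\varepsilon/2$. By (b) we can then choose $r$ such that $6\pi\cdot|w_T(x)-w_T^{\IH}|\le\varepsilon/2$ holds for $x\in Y$. By (a) the function $6\pi\cdot(w_T+3aT^{-1/2})$ is bounded on all of $W$ by a constant $A$ depending only on $b$ and $T$. This proves the theorem.
\end{proof}

\section{Standard fillings of hyperbolic pieces}\label{sec:fillings}

Let $P$ be a complete connected oriented hyperbolic $3$-manifold of finite volume, and let $\mu\colon\pi_1(P)\to G$ be a homomorphism. The sets $P^\mu_R$ are as in Definition~\ref{def:thin}. A constant is called \emph{universal} if it depends on none of $P$, $\mu$ and $N$.

\subsection{The truncated piece}

Fix a Margulis constant $\varepsilon_0\le1$. Thus the points of $P$ which lie on essential loops of length less than $\varepsilon_0$ form a disjoint union of tubes and cusps. These are foliated, away from the cores of the tubes, by flat tori. For such a torus $T$ let $\sigma(T)\in(0,\infty]$ be the least flat length of a non-trivial element in the kernel of $\pi_1(T)\to G$. If $T$ has trivial image, this is the systole of $T$.

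Put $\ell_0=\varepsilon_0/3$. The torus at distance $2$ from a geodesic of length $\ell$ has area $2\pi\ell\sinh(2)\cosh(2)$. Hence there is a universal $\ell_1\in(0,\ell_0)$ such that this torus has systole less than $\ell_0$ whenever $\ell<\ell_1$. We select the following tori:
\begin{enumerate}
\item[(i)] around each primitive closed geodesic of length less than $\ell_1$ which is killed by $\mu$, the torus $T$ of radius greater than $2$ with $\sigma(T)=\ell_0$;
\item[(ii)] in each cusp on which $\mu$ is not injective, the torus $T$ with $\sigma(T)=\ell_0$;
\item[(iii)] in each cusp on which $\mu$ is injective, a torus $T$ far out in the cusp.
\end{enumerate}
The \emph{truncated piece} $P_0$ is the compact manifold obtained by removing from $P$ the open tubes and cusp ends bounded by these tori. Let $\eta$ be the total area of the tori of type (iii). We can make $\eta$ arbitrarily small without changing the topology of $P_0$.

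\begin{lemma}\label{lem:truncated}\
\begin{enumerate}[font=\normalfont]
\item We have $\area(\partial P_0)\le\vol(P^\mu_{\varepsilon_0})+\eta$;
\item Every essential loop in $P$ which meets $P_0$ and is killed by $\mu$ has length at least $\min\{\ell_1,\ell_0/4\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T$ be of type (i) or (ii). Its curve of length $\ell_0$ in the kernel is essential in $P$, because in case (i) the meridian is longer than $2\pi$. Moving $T$ outwards by a distance at most $1$ multiplies lengths by less than $3$. So the outer collar of width $1$ lies in $P^\mu_{\varepsilon_0}$, inside the Margulis tube or cusp containing $T$. These collars are disjoint, and each has volume at least $\area(T)$.

(2) Consider such a loop of length less than $\varepsilon_0$, based at $x\in P_0$. It lies in a Margulis tube or cusp. In a tube, $\mu$ kills the core, because $G$ is torsion-free. If the core has length at least $\ell_1$, we are done. In all other cases $x$ lies on a flat torus $T'$ with $\sigma(T')\ge\ell_0$, whose radius exceeds $2$ if it lies in a tube. The loop stays within distance $1$ of $T'$, and the normal projection to $T'$ multiplies its length by at most $4$.
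\end{proof}

\subsection{The $L^2$-torsion of a standard filling}

Every boundary torus $T$ of $P_0$ with trivial image is flat with systole $\ell_0$. Choose a reduced basis $s_1,s_2$ of the lattice $\pi_1(T)$, so that the angle between $s_1$ and $s_2$ lies in $[\pi/3,2\pi/3]$.

\begin{definition}[Standard filling]
A \emph{standard filling} of $P$ is a manifold $Q$ obtained from $P_0$ by Dehn filling each boundary torus with trivial image along one of its two slopes $s_1$ and $s_2$.
\end{definition}

The homomorphism $\mu$ induces a map $Q\to N$, and all boundary tori of $Q$ have infinite image.

\begin{theorem}[The $L^2$-torsion of a standard filling]\label{the:filling}
For every $\varepsilon>0$ there are $R,C>0$, depending only on $\varepsilon$, such that every $L^2$-acyclic standard filling $Q$ of $P$ satisfies
\[
6\pi\cdot\tau(Q)\,\le\,(1+\varepsilon)\cdot\vol(P)+C\cdot\vol(P^\mu_R).
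\]
\end{theorem}

\begin{proof}
We first extend the hyperbolic metric of $P_0$ over $Q$. Fix a smooth function $\psi\colon[0,1]\to[0,1]$ which equals $1$ near $0$ and vanishes on $[1/2,1]$.

Let $T$ be a boundary torus of $P_0$. Let $g_t$ be the flat metric of the parallel torus at depth $t\in[0,1]$ in the removed tube or cusp. Attach to $T$ the collar $T\times[0,1]$ with the metric
\[
dt^2+\psi(t)\cdot g_t+(1-\psi(t))\cdot g_0.
\]
It continues the hyperbolic metric smoothly and ends in a product with $(T,g_0)$. Since the tubes have radius greater than $2$, its curvature tensor and all derivatives of it are universally bounded.

For $L\ge\ell_0$ define $\rho$ by $2\pi\sinh(\rho)=L$. Let $D_L$ be the disk of radius $\rho+1$ with the metric $dt^2+\varphi(t)^2d\theta^2$, where $\varphi(t)=\sinh(t)$ for $t\le\rho$ and
\[
\varphi(\rho+t)=\psi(t)\cdot\sinh(\rho+t)+(1-\psi(t))\cdot\sinh(\rho)\qquad\text{for }t\in[0,1].
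\]
These disks are rotationally symmetric and have uniformly bounded geometry. Near the boundary $D_L$ is a product with a circle of length $L$, and its area is at most a universal multiple of $L$.

Suppose that $T$ is filled along a slope $s\in\{s_1,s_2\}$ of length $L$. Then $(T,g_0)$ is the quotient of $\partial D_L\times\IR$ by a screw motion whose translation length is $\area(T)/L$. Since the basis is reduced, this length is at least $\ell_0/2$. We use the quotient of $D_L\times\IR$ by the same screw motion as the filling solid torus. Its volume is at most a universal multiple of $\area(T)$.

This gives a metric on $Q$ which is a product near the boundary. Put $W=Q$ if $Q$ is closed. Otherwise let $W$ be the double of $Q$, mapped to $N$ by folding. In this case $W$ is $L^2$-acyclic with $\tau(W)=2\cdot\tau(Q)$ by Lemma~\ref{lem:tori}~(2).

The curvature tensor of $\overline W$ and its derivatives are universally bounded. Unit balls in $\overline W$ have universally positive volume. Over $P_0$ this follows from Lemma~\ref{lem:truncated}~(2), over the collars from $\sigma(T)\ge\ell_0$, and over the solid tori from the bound on the translation length. By~\cite[Theorem~4.7]{CGT} the injectivity radius is then universally bounded below. Hence $\overline W$ has $b$-bounded geometry for a universal $b$.

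Let $r$ and $A$ be given by Theorem~\ref{the:upper} for $b$ and $\varepsilon$, and put $R=2r$. Let $Y$ be the set of points of $P_0\setminus P^\mu_R$ at distance more than $r$ from $\partial P_0$. The $r$-ball around a lift of a point of $Y$ is a hyperbolic ball. The $r$-neighborhood of $\partial P_0$ in $P_0$ has volume at most a universal multiple of $e^{2r}\cdot\area(\partial P_0)$. Lemma~\ref{lem:truncated}~(1) therefore gives
\[
\vol(Q\setminus Y)\le c_r\cdot\bigl(\vol(P^\mu_R)+\eta\bigr)
\]
for a constant $c_r$ depending only on $r$. We apply Theorem~\ref{the:upper} to $Y$, or to its double, and obtain
\[
6\pi\cdot\tau(Q)\le(1+\varepsilon)\cdot\vol(P)+A\cdot c_r\cdot\bigl(\vol(P^\mu_R)+\eta\bigr).
\]
The left hand side does not depend on $\eta$. Letting $\eta$ tend to zero finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{the:main}}

We may assume $\vol(N)>0$. In particular $G$ is not virtually abelian.

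\subsection{Simplifying a degree zero model}

\begin{lemma}\label{lem:refill}
Let $W=E\cup_TV$ be a degree zero model for $N$, where $T=\partial E=\partial V$ is a torus and $V$ has trivial image. Let $s_1,s_2$ be a basis of $H_1(T;\IZ)$. Then at least one of the Dehn fillings $E(s_1)$ and $E(s_2)$ is a degree zero model for $N$.
\end{lemma}

\begin{proof}
Since $N$ is aspherical, we can assume that $f\colon W\to N$ is constant on $V$. Extend $f|_E$ by the constant map over the filling solid torus. The old and the new map both factor through $W/V$. Hence the new map is $\pi_1$-surjective and sends the fundamental class to zero.

Since $W$ is $L^2$-acyclic, the Mayer-Vietoris sequence gives an isomorphism
\[
\cald^2=H_1(T;\cald)\xrightarrow{\cong}H_1(E;\cald)\oplus H_1(V;\cald).
\]
We have $H_1(V;\cald)=\cald\otimes_\IQ H_1(V;\IQ)\ne0$, because $\partial V$ is a torus. So $H_1(E;\cald)$ has dimension at most one and is spanned by $s_1$ and $s_2$. It is therefore spanned by one of them, say $s_i$. Another application of the Mayer-Vietoris sequence gives $H_1(E(s_i);\cald)=0$. Now apply Lemma~\ref{lem:tori}~(3).
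\end{proof}

\begin{lemma}\label{lem:simplify}
Let $W$ be a degree zero model for $N$. Suppose that a finite family $\calt$ of disjoint tori cuts $W$ into Seifert manifolds and truncated pieces $(P_i)_0$, $i\in I$, as in Section~\ref{sec:fillings}. Then there are a subset $J\subseteq I$, an $L^2$-acyclic standard filling $Q_j$ of $P_j$ for each $j\in J$, and a degree zero model $W'$ for $N$ with
\[
\tau(W')=\sum_{j\in J}\tau(Q_j).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Tori with trivial image.} Cut $W$ along those tori of $\calt$ which have trivial image. Let $e$ be the number of these tori, let $m$ be the number of resulting components, and let $m_0$ be the number of components with trivial image. Since $H_1(W;\cald)=H_0(W;\cald)=0$, the Mayer-Vietoris sequence in degree zero gives $e=m_0$. The dual graph is connected, so $m\le e+1$.

If $m=m_0$, then the dual graph has first Betti number one and all components have trivial image. Then $G$ is cyclic, which we have excluded. Hence $m=e+1$. So the dual graph is a tree, and exactly one component $W_0$ has non-trivial image. Every boundary torus of $W_0$ therefore cuts off a submanifold of $W$ with trivial image.

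By Lemma~\ref{lem:refill} we can replace these submanifolds by solid tori, one after the other. Whenever the adjacent piece of $W_0$ is a truncated piece, we use the reduced basis chosen in Section~\ref{sec:fillings}. We get a degree zero model $W_1$. The remaining tori of $\calt$ have infinite image. By Lemma~\ref{lem:tori}~(2) they cut $W_1$ into $L^2$-acyclic pieces. Each piece $Q$ is of one of the following types:
\begin{enumerate}
\item[(a)] a standard filling of some $P_j$;
\item[(b)] a Seifert manifold whose regular fiber has infinite image;
\item[(c)] a Seifert manifold $Z$ whose regular fiber has trivial image, with solid tori attached to its boundary tori with trivial image.
\end{enumerate}
No solid tori are attached in (b), since every boundary torus contains a regular fiber.

\emph{Step 2: Pieces of type} (c). Let $Q$ be such a piece. Let $S$ be the surface underlying the base orbifold of $Z$, with a disk attached for each filled torus. The Seifert projection extends to a $\pi_1$-surjective map $p\colon Q\to S$. The kernel of $\pi_1(Z)\to\pi_1(S)$ is normally generated by the regular fiber, the singular fibers and the filled tori. Since $G$ is torsion-free, all of these have trivial image. Hence we can assume after a homotopy that $f|_Q=h\circ p$ for a map $h\colon S\to N$.

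The map $p$ is surjective on $H_0(-;\cald)$ and $H_1(-;\cald)$. So these groups vanish for $S$. It follows that $\pi_1(S)$ is infinite and $\chi(S)\ge0$. If $S$ were closed, then $Q=W_1$ and $G$ would be virtually abelian. Thus $S$ is an annulus or a M\"obius band.

Let $p'\colon Q'\to S$ be the circle bundle with orientable total space. Identify $\partial Q'$ with $\partial Q$ by an orientation preserving bundle isomorphism over $\partial S$. Replace $Q$ by $Q'$ and $f|_Q$ by $h\circ p'$. The map to $N$ stays $\pi_1$-surjective. The image of the fundamental class changes by an element coming from $H_3(S;\IZ)=0$.

The manifold $Q'$ is $T^2\times[0,1]$ or the twisted interval bundle over the Klein bottle. In both cases it has a second Seifert fibration, whose regular fiber projects to a boundary circle of $S$. This circle has infinite image, because the boundary tori of $Q$ do. So $Q'$ is of type (b), and the new closed manifold is $L^2$-acyclic by Lemma~\ref{lem:tori}.

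After treating all pieces of type (c) we obtain a degree zero model $W'$ with pieces of types (a) and (b) only. The formula for $\tau(W')$ follows from Lemma~\ref{lem:tori}~(1) and~(2).
\end{proof}

\subsection{Comparing the two bounds}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Let $R$ and $C$ be given by Theorem~\ref{the:filling}. Cut $M$ along its Jaco-Shalen-Johannson tori and along the tori of type (i) in its hyperbolic pieces. By geometrization the result consists of Seifert manifolds, among them the removed tubes, and of one truncated piece $P_0$ for each hyperbolic piece $P$. The boundary tori of $M$ have infinite image by Lemma~\ref{lem:tori}~(3).

(2) Let $W=M\cup_{\partial M}U$ be as in Definition~\ref{def:degenerate}. It is $L^2$-acyclic by Lemma~\ref{lem:tori}, and hence a degree zero model. Theorem~\ref{the:lower}, Lemma~\ref{lem:simplify} and Theorem~\ref{the:filling} give
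\begin{align*}
2\cdot\vol(N)\,\le\,6\pi\cdot\tau(W')&\,=\,\sum_{j\in J}6\pi\cdot\tau(Q_j)\\
&\,\le\,(1+\varepsilon)\cdot\vol(M)+C\cdot\thin_R(\mu).
\end{align*}

(1) Suppose first that $M$ is closed. If $\mu$ is degenerate, we use (2). Otherwise $N$ is closed and $\mu$ is induced by a map of non-zero degree, so that $\vol(N)\le\vol(M)$ by~\cite{Gromov}.

If $\partial M\ne\emptyset$, let $W$ be the double of $M$, mapped to $N$ by folding. It is $L^2$-acyclic by Lemma~\ref{lem:tori}~(2). Since $H_3(M;\IZ)=0$, it is a degree zero model. Each truncated piece of $M$ occurs twice in $W$. Hence the argument for (2) yields the same inequality with the right hand side multiplied by two. This finishes the proof.
\end{proof}

\section{Epimorphisms of fundamental groups and the volume}

\subsection{Proof of Theorem~\ref{the:linear}}

S\'anchez-Peralta~\cite{SP} proved that locally indicable $3$-manifold groups are Lewin groups. If $b_1(N)\ge1$, then $G$ is locally indicable by~\cite{Howie}, and his theorem says that $\cald$ is the universal skew field of fractions of $\IQ G$. In particular the rank over $\cald$ of a matrix over $\IZ G$ is at least the rank over $\IQ$ of its image under the augmentation. We need the following direct consequence.

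\begin{lemma}\label{lem:acyclic}
Let $f\colon M\to N$ be a $\pi_1$-surjective map of admissible $3$-manifolds with $b_1(N)\ge1$. Suppose that $b_1(M)=1$ or that $f$ is bijective on rational homology. Then $\pi_1(f)$ is $L^2$-acyclic.
\end{lemma}

\begin{proof}
In the first case choose a $CW$-model of $M$ with one $0$-cell and $n$ one-cells. The second differential has rank $n-1$ over $\IQ$ and hence rank at least $n-1$ over $\cald$. The first differential is non-zero over $\cald$. So $H_1(M;\cald)=0$, and Lemma~\ref{lem:tori}~(3) applies.

In the second case the mapping cone of $C_*(\overline M)\to C_*(\widetilde N)$ is acyclic over $\IQ$ and hence over $\cald$. Therefore $H_*(M;\cald)\cong H_*(N;\cald)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:linear}]
If $b_1(N)=0$ holds in (2), then both manifolds are closed and the map has non-zero degree, so $\vol(N)\le\vol(M)$. In all other cases the epimorphism $\mu$ is $L^2$-acyclic by Lemma~\ref{lem:acyclic}. Now apply Theorem~\ref{the:main}~(1) with $\varepsilon=1$ and use $\thin_R(\mu)\le\vol(M)$.
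\end{proof}

\subsection{Proof of Theorem~\ref{the:exact}}

\begin{lemma}\label{lem:dichotomy}
Let $M$ be admissible, let $N$ be hyperbolic, and let $\mu\colon\pi_1(M)\to\pi_1(N)$ be an $L^2$-acyclic epimorphism. Then $\mu$ is degenerate or $\vol(N)\le\vol(M)$.
\end{lemma}

\begin{proof}
Every boundary torus of $M$ has infinite image. If $\mu$ is not injective on such a torus, then its image is infinite cyclic and $\mu$ kills exactly one slope. Fill all these slopes to obtain a manifold $M'$ with a map $f\colon M'\to N$. The cores of the solid tori have infinite image.

Every subgroup of $G$ isomorphic to $\IZ^2$ is peripheral. So we can homotope $f$ to a map of pairs $(M',\partial M')\to(N,\partial N)$. Suppose that its degree is non-zero. Then $\vol(N)\le\vol(M)$, since the simplicial volume increases neither under such maps nor under Dehn filling, see~\cite{Gromov} and~\cite[Section~6.5]{Thurston}.

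Suppose that the degree is zero. Then for each component $T$ of $\partial N$ the components of $\partial M'$ which map to $T$ have total degree zero. We claim that together they bound, over $T$, a union of Seifert manifolds whose regular fibers are non-trivial in $\pi_1(T)=\IZ^2$.

Consider disjoint unions of oriented tori with maps to $T$ which are non-trivial on the fundamental group of each component. Up to bordisms of the kind just described they form an abelian group. Let $\langle u,v\rangle$ be the class of a torus with an oriented basis mapping to $u,v\in\IZ^2$. Then $\langle u,v\rangle=-\langle v,u\rangle$. For $u\ne0$, the product of a circle with a pair of pants gives $\langle u,v+v'\rangle=\langle u,v\rangle+\langle u,v'\rangle$, and a solid torus gives $\langle u,u\rangle=0$. These relations imply $\langle u,v\rangle=\det(u,v)\cdot\langle e_1,e_2\rangle$ for the standard basis $e_1,e_2$. This proves the claim.

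Attach these bordisms to $M'$ and discard closed components of them. We obtain a closed manifold $W=M\cup_{\partial M}U$ with a map to $N$. If $\partial N\ne\emptyset$, then $H_3(N;\IZ)=0$. If $N$ is closed, then $W=M'$ has degree zero. In both cases $\mu$ is degenerate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:exact}]
Let $R$ and $C$ be the constants of Theorem~\ref{the:main} for $\varepsilon=1/2$, and put $\delta=1/(2C)$. By Lemma~\ref{lem:dichotomy} we can assume that $\mu$ is degenerate. Then
\[
2\cdot\vol(N)\le\tfrac32\cdot\vol(M)+C\delta\cdot\vol(M)=2\cdot\vol(M).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Let $R$ and $\delta$ be as in Theorem~\ref{the:exact}. Choose $L\ge R$ with $(2\sinh(R/2)/L)^2\le\delta$. The epimorphism $\mu$ is $L^2$-acyclic by Lemma~\ref{lem:acyclic}. It is bijective on first homology, so every parabolic element of its kernel is conjugate to a power of the longitude. The loxodromic elements of the kernel have translation length at least $R$. Hence $(X_K)^\mu_R$ lies in the image of the cusp neighborhood on whose boundary the longitude has length $2\sinh(R/2)$. Comparing with the maximal cusp gives $\thin_R(\mu)\le\delta\cdot\vol(K)$, and Theorem~\ref{the:exact} applies.
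\end{proof}

\begin{remark}\label{rem:limit}
The error term cannot be removed from Theorem~\ref{the:filling}, even if one allows $\varepsilon=1$. For the figure-eight knot and the abelianization, $\tau$ is the logarithmic Mahler measure $\ln((3+\sqrt5)/2)$ of the Alexander polynomial. So $6\pi\cdot\tau$ is almost nine times the volume. Here the target has volume zero, and all of the torsion comes from the homology of the kernel. To answer Question~\ref{que:volume} in full along these lines, one would have to show that the excess caused by short loops in the kernel is always accounted for by the complex $E_*$ in the proof of Theorem~\ref{the:lower}.
\end{remark}

\end{document}
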